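# Higher real K-theories at odd primes: the group action, the differentials, and duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd and let $n=m(p-1)$. We prove the conjecture of Hill, Hopkins and Ravenel that finite subgroups of the Morava stabilizer group act linearly on the Lubin–Tate ring $\pi_*E_n$. We determine all differentials in the Tate spectral sequence for $C_p$ acting on $E_n$, and we compute the Gross–Hopkins dual of $E_n^{hC_p}$. It follows that the $K(n)$-local category has exotic invertible objects whenever $p-1$ divides $n$. The proofs need no odd-primary analogue of Real bordism. Its role is played by the residue map on the circle Tate construction.

## 1. Introduction

Let $E=E_n$ be the Lubin–Tate spectrum of the Honda formal group over $\mathbb F=\mathbb F_{p^n}$. Write $\mathbb W=W(\mathbb F)$ and, from now on, $E_t=\pi_tE$. Let $\mathfrak m\subset E_*$ be the maximal homogeneous ideal. The group $\mathbb G_n=\mathbb S_n\rtimes\mathrm{Gal}(\mathbb F/\mathbb F_p)$ acts on $E$ by $\mathbb E_\infty$-maps. The spectra $E^{hG}$ with $G$ finite are the higher real K-theories. The Gross–Hopkins dual of $X$ is $IX=\mathrm{map}(M_nX,I_{\mathbb Q/\mathbb Z})$.

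### Previous results

At $p=2$ the subject rests on Real bordism.

- Greenlees and Meier [GM] proved Gorenstein duality for $BP\mathbb R\langle n\rangle$ and $E\mathbb R(n)$.
- Hahn and Shi [HS] computed the spectral sequence for $E^{hC_2}$ at all heights.
- Beaudry, Hill, Shi and Zeng [BHSZ] linearized the action of cyclic 2-groups on $E_*$.
- Heard, Li and Shi [HLS] proved $I(E^{hC_2})\simeq\Sigma^{n+4}E^{hC_2}$ and deduced that exotic invertible spectra exist at every height.

At odd primes, the corresponding results were known at height $n=p-1$. The spectral sequence is due to Hopkins and Miller (see [Na]), the dual to Barthel, Beaudry and Stojanoska [BBS], and the exotic element to Beaudry, Goerss, Hopkins and Stojanoska [BGHS].

Above height $p-1$, Hill, Hopkins and Ravenel proposed a linear model for $E_*$ and, assuming it, a pattern of differentials. See [HSW, §1] and [BR, Conjecture 0.3]. The model for $p=3$, $n=6$, $G=C_9$ is established in a recent preprint on the 3-primary Kervaire problem [OAI].

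### New results

Throughout, $p$ is odd, $n=m(p-1)$, and $C=\langle\gamma\rangle\subset\mathbb S_n$ has order $p$. Put $\mathrm{Tr}=1+\gamma+\dots+\gamma^{p-1}$ and $\bar\rho=\mathbb Z[C]/(\mathrm{Tr})$. The symbol $\doteq$ means equality up to a factor in $\mathbb F_p^\times$.

**Theorem A (linearization).** *Let $G\subset\mathbb S_n$ be finite, with Sylow $p$-subgroup $P\supset C$ of order $p^e$. Write $n=(p-1)p^{e-1}l$. There is a $G$-stable submodule $M\subset E_{-2}$, isomorphic over $\mathbb W[P]$ to $(\mathbb W\otimes\mathrm{Ind}_C^P\bar\rho)^{\oplus l}$, such that*
$$E_*\cong\mathrm{Sym}_{\mathbb W}(M)[\Delta^{-1}]^\wedge_{\mathfrak m}$$
*as graded rings with $G$-action. Here $\Delta$ is the product of the conjugates of a unit of $E_*$ lying in $M$. Moreover, the transfer $\pi_{-2}E\to\pi_{-2}E^{hC}$ vanishes on $M$.*

**Theorem B (differentials).** *The Tate spectral sequence of $E$ has*
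$$\hat H^*(C;E_*)=\Omega[b^{\pm1}],\qquad \Omega=\mathbb F[[N_1\delta^{1-p},\dots,N_{m-1}\delta^{1-p^{m-1}}]][\delta^{\pm1}]\otimes\Lambda(h_1,\dots,h_m).$$
*The bidegrees $(s,t)$ are*
$$|b|=(-2,0),\quad|\delta|=(2p-2,2p),\quad|N_i|=(p^i-1)|\delta|,\quad|h_i|=(2(p-1)p^{i-1}-1,\ 2p^i-2).$$
*The ring $\Omega$ consists of permanent cycles. There is a unit $N_m\in\Omega$ such that all differentials follow by the Leibniz rule from*
$$d_{2p^i-1}\big(b^{p^{i-1}}\big)=h_i,\qquad d_{2(p-1)(p^i-1)+1}\big(h_i\,b^{(p-1)p^{i-1}}\big)\doteq N_i\qquad(1\le i\le m).$$
*The minimal period of the $C$-spectrum $E$ is $2p^{m+1}$.*

As usual, this determines the homotopy fixed point spectral sequence of $E^{hC}$. For $m=1$ it is the theorem of Hopkins and Miller.

Let $\lambda$ be a nontrivial two-dimensional real representation of $C$.

**Theorem C (duality).** *There are equivalences of $C$-equivariant $E$-modules*
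$$IE\simeq S^{2-\lambda-\frac n2\lambda}\otimes E\simeq\Sigma^{d_1}E,\qquad d_1=m(p^{m+1}+1)-2(p+p^2+\dots+p^m).$$
*If $G\subset\mathbb G_n$ is finite and $|G\cap\mathbb S_n|=pq$ with $p\nmid q$, then $I(E^{hG})\simeq\Sigma^dE^{hG}$ whenever*
$$d\equiv d_1\pmod{2p^{m+1}},\qquad d\equiv2\tfrac{p^n-1}{p-1}-n\pmod{2q}.$$

The shift has the same two parts as in [GM]. The term $2-\lambda$ is the Anderson self-duality shift of $H\underline{\mathbb Z}$, and $\frac n2\lambda$ accounts for the generators in Theorem A.

Write $IS^0\simeq S^{n^2-n}\otimes S\langle\det\rangle\otimes P_n$ in the $K(n)$-local category. By [HG, St], $P_n$ lies in the exotic Picard group $\kappa_n$, which consists of the invertible spectra whose Morava module is that of the sphere.

**Theorem D (exotic invertible spectra).** *The spectrum $P_n$ is nontrivial, so $\kappa_n\ne0$ whenever $(p-1)\mid n$. More precisely, if $P_n^{\otimes j}$ is trivial, then $p^m$ divides $jc$, where*
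$$c=\tfrac n2\big(m(p-2)-1\big)-1.$$
*In particular $P_n$ has order at least $p^m$ unless $p\mid 2m^2+m-2$.*

When $p\nmid n$, Theorem C covers every finite subgroup whose intersection with $\mathbb S_n$ has order divisible by $p$. We do not prove duality when $p^2$ divides that order.

## 2. Conventions

Spectra are $p$-local, and a $G$-spectrum is a functor $BG\to\mathrm{Sp}$. We write $\mathrm{tr}\colon\pi_*X\to\pi_*X^{hC}$ for the transfer. Let $\rho$ be the real regular representation of $C$. Power maps identify the spheres of all nontrivial two-dimensional representations, so $S^{2\rho}\simeq S^{2+(p-1)\lambda}$.

We use three standard properties of the Tate construction [NS, §I.3].

* **(T1)** It is lax symmetric monoidal.
* **(T2)** It kills $K\otimes X$ when $K$ is a finite free $C$-complex. Hence $(S^V\otimes X)^{tC}\simeq\Sigma^{\dim V^C}X^{tC}$, naturally in $X$.
* **(T3)** If $X$ is connective, then $\pi_0X^{hC}\to\pi_0X^{tC}$ is onto.

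An $\mathbb E_\infty$-ring $R$ with $C$-action has an equivariant multiplication $R^{\otimes C}\to R$. So $y\in\pi_{2k}R$ has a norm $N(y)\colon S^{2k\rho}\to R$, as in [HHR], with underlying class $\prod_a\gamma^ay$. The norm is multiplicative, and it is additive modulo transfers. Also $N(\gamma y)=N(y)$, because $\gamma$ lies in the connected group of equivariant unitary automorphisms of $2\rho=\mathbb C[C]$.

Fix a unit $u\in E_2$ and a $p$-typical orientation $x\in\tilde E^2(\mathbb{CP}^\infty)$, with formal group law $F$. Then $\mathfrak m=(p,v_1,\dots,v_{n-1})$ and $v_n$ is a unit. For $g\in\mathbb S_n$, define $t_i(g)\in E_{2p^i-2}$ by
$$x={\textstyle\sum^F_{i\ge0}}\,t_i(g)(gx)^{p^i},\qquad t_0=1.$$

Write $\mathbb S_n=\mathcal O_D^\times$, and normalize the valuation of $D$ by $v(p)=n$. If $v(g-1)=l>0$, then $g$ acts trivially on $E_*/\mathfrak m$, the elements $t_1(g),\dots,t_{l-1}(g)$ lie in $\mathfrak m$, and $t_l(g)$ is a unit. An element of order $p^e$ has $l=n/((p-1)p^{e-1})$.

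## 3. A residue, and the proof of Theorem A

**Proposition 3.1.** *There is a unit $z\in E_{-2}$ with $\mathrm{tr}(z)=0$ in $\pi_{-2}E^{hC}$.*

*Proof.* Let the circle $\mathbb T$ act trivially on $E$, and put $w=ux$. There is a $C$-equivariant cofibre sequence
$$E^{h\mathbb T}\to E^{t\mathbb T}\to\Sigma^2E\otimes\mathbb{CP}^\infty_+ .$$
The first map is an $\mathbb E_\infty$-map [NS, §I.4], and on $\pi_0$ it is $E_0[[w]]\subset E_0((w))$. Collapsing $\mathbb{CP}^\infty$ gives an equivariant $E$-linear map $E^{t\mathbb T}\to\Sigma^2E$. Its target is $K(n)$-local, so it extends to
$$\mathrm{Res}\colon L=L_{K(n)}E^{t\mathbb T}\longrightarrow\Sigma^2E .$$
This map is equivariantly null on $E^{h\mathbb T}$. The element $\mathrm{Res}(w^{-1})$ is a unit, because $w^{-1}$ generates the submodule of $E_*\mathbb{CP}^\infty$ killed by $w$, which is the image of the bottom cell.

The ring $L$ is even periodic, and $\pi_0L=E_0((w))^\wedge_{\mathfrak m}$ is local with residue field $\mathbb F((w))$. The group $C$ acts faithfully on this field, since it acts faithfully on the Honda formal group. So some element of $\pi_0L$ has unit trace. Dividing by that trace gives $\theta\in\pi_0L$ with $\mathrm{Tr}\,\theta=1$. It follows that $H^{>0}(C;\pi_*L)=0$, and so
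$$\pi_0L^{hC}=(\pi_0L)^C.\tag{1}$$

Next, the ring map $\pi_0(E^{h\mathbb T})^{hC}\to\mathbb F[[w]]^C$ is onto. Indeed, the target is the power series ring over $\mathbb F$ on $\prod_a\gamma^aw$. This generator and the constants $\mathbb F=\mathbb F^p$ are reductions of norms, and the transfers give a nonzero ideal.

The element $\mathrm{Tr}(w^{-1})\in\mathbb F((w))$ has valuation at least $-1$. Its valuation is divisible by $p$ if it is nonzero, because it is invariant. So it lies in $\mathbb F[[w]]^C$. Lift it to $\phi\in\pi_0(E^{h\mathbb T})^{hC}$, and set
$$\psi=w^{-1}+\theta\,\big(\phi-\mathrm{Tr}(w^{-1})\big)\in\pi_0L .$$
Then $\mathrm{Tr}\,\psi=\phi$, so $\mathrm{tr}\,\psi=\phi$ by (1). Put $z=\mathrm{Res}(\psi)$. Then $\mathrm{tr}(z)=\mathrm{Res}(\phi)=0$. Finally, $z$ is a unit because $\psi\equiv w^{-1}$ modulo $\mathfrak m$. ∎

Let $V=E_{-2}/(p,\mathfrak m^2)$. It has $\mathbb F$-basis $e_j=v_ju^{-p^j}$ for $1\le j\le n$. Put $e_j=0$ for $j\le0$.

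**Lemma 3.2.** *If $v(g-1)=l>0$, then $(g-1)e_j$ is a unit multiple of $e_{j-l}$ plus a combination of the $e_i$ with $i<j-l$.*

*Proof.* The element $u^p$ is $g$-invariant modulo $(p,\mathfrak m^2)$. By the right unit formula [Ra, §4.3],
$$gv_j\equiv\sum_{i=1}^jv_i\,t_{j-i}(g)^{p^i}\pmod{(p,\mathfrak m^2)}.$$
The terms with $0<j-i<l$ lie in $\mathfrak m^2$, and $t_l(g)$ is a unit. ∎

*Proof of Theorem A.* Let $Z$ be the kernel of $\mathrm{tr}\colon E_{-2}\to\pi_{-2}E^{hC}$. It is stable under the normalizer of $C$. It is a $\mathbb W$-submodule, because $\mathbb Z_p$ and the Teichmüller representatives lift to $\pi_0E^{hC}$, the latter as norms.

The centralizer of $C$ in $D$ is a central division algebra of degree $m$ over $\mathbb Q_p(\zeta_p)$. Its uniformizer $\pi$ therefore has $v(\pi)=1$. Apply Lemma 3.2 to $g=1+\pi$. For the unit $z$ of Proposition 3.1, the elements $(g-1)^iz\in Z$ with $0\le i<n$ give a basis of $V$. Hence
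$$Z\to V\text{ is onto.}\tag{2}$$

The group $P=G\cap(1+\pi\mathcal O_D)$ is normal in $G$. It is cyclic, being a finite $p$-subgroup of a division ring with $p$ odd. So $G=P\rtimes T$ with $p\nmid|T|$.

Let $g$ now be a generator of $P$. By Lemma 3.2, the $\mathbb F[T]$-module $V/(g-1)V$ has dimension $l$. Lift it to a projective $\mathbb W[T]$-module $M_0$. By (2), the projection $M_0\to V/(g-1)V$ lifts $T$-equivariantly to $Z$. Since $\mathrm{Tr}$ kills $Z$, we obtain a $G$-map
$$M=\big(\mathbb W[P]/(\mathrm{Tr})\big)\otimes_{\mathbb W}M_0\longrightarrow Z .$$

The map $M/p\to V$ is onto by Nakayama's lemma, and both sides have dimension $n$. So it is an isomorphism. Thus $M$ embeds in $E_{-2}$ and has a basis $y_1,\dots,y_n$ in which $y_n$ is a unit and
$$E_*=\mathbb W[[y_1/y_n,\dots,y_{n-1}/y_n]][y_n^{\pm1}].$$
This is the assertion. ∎

## 4. The Tate spectral sequence

For a $C$-spectrum $X$, put $\mathcal F^tX=(\tau_{\ge t}X)^{tC}$. The graded pieces have $\pi_j\mathrm{gr}^t=\hat H^{t-j}(C;\pi_tX)$, and the associated spectral sequence $\mathcal E_r(X)$ is the Tate spectral sequence. We call $j$ the *stem*, and we call $d_{\ell+1}$ the differential of *length* $\ell$.

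Let $\partial\colon\pi_j\mathrm{gr}^t\to\pi_{j-1}\mathcal F^{t+1}$ be the boundary map. A class $\xi$ *survives to length* $\ell$ if $\partial\xi$ lifts to $\mathcal F^{t+\ell}$. The leading term of a lift then represents $d_{\ell+1}\xi$. A *permanent cycle* is a class with $\partial\xi=0$.

By (T1), $\mathcal F=\mathcal F^*E$ is a filtered $\mathbb E_\infty$-ring. Let $\beta\in H^2(C;\mathbb Z)$ be the Euler class of $\lambda$, and put $b=\beta^{-1}$.

### Two families of permanent cycles

For $y\in E_{2k}$, the norm lifts to a map $S^{2k\rho}\to\tau_{\ge2kp}E$. By (T2) it defines
$$\bar N(y)\in\pi_{2k}\mathcal F^{2kp},\quad\text{with leading term }(-\beta^{p-1})^k\textstyle\prod_a\gamma^ay .$$
Put $\delta=\bar N(u)$. We use the same symbol for such a class and for its leading term.

Following [HSW], let $T_k$ be the cofibre of the transfer $S^{2k\rho-2}\to C_+\otimes S^{2k\rho-2}$. It is a wedge of spheres of dimension $2kp-2$, with homology $\bar\rho$. A *good element* is a class $z\in E_{2kp-2}$ together with an extension to an equivariant map $T_k\to E$. Every element of $Z$ is good. Multiplying by a power of $N(u)$ moves any good element to degree $-2$.

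By (T2), $\mathrm{map}(T_k,Y)^{tC}\simeq\Sigma^{1-2k}Y^{tC}$, naturally in $Y$. Taking $Y=\tau_{\ge2kp-2}E$, we see that a good element defines
$$h(z)\in\pi_{2k-1}\mathcal F^{2kp-2}.$$

**Lemma 4.1.** *Every element of $\pi_{2k-1}\mathcal F^{2kp-2}$ has the form $h(z)$. Under the identification $\hat H^{\rm odd}(C;A)=\ker(\mathrm{Tr})/(\gamma-1)A$, the leading term of $h(z)$ is $\doteq[z]$.*

*Proof.* If $Y$ is $(2kp-2)$-connective, then $\mathrm{map}(T_k,Y)$ is connective. So (T3) gives the first claim. For $Y=\Sigma^{2kp-2}H\bar\rho$, the same argument shows that the tautological map gives a generator of $\hat H^{\rm odd}(C;\bar\rho)=\mathbb F_p$. The second claim follows by naturality. ∎

### The initial page

Let $J\subset E_*$ be the ideal generated by $(\gamma-1)E_*$, and put $B=E_*/J$. Apply Theorem A with $G=C$. Choose generators $z_1,\dots,z_m$ of $M$ such that $z_m$ is a unit and the others lie in $\mathfrak m$. Since $\mathrm{Tr}\,z_m=0$, we have $p\in J$, and
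$$B=\mathbb F[[z_1/z_m,\dots,z_{m-1}/z_m]][z_m^{\pm1}].$$
Comparing dimensions gives $E_{-2}/(J+\mathfrak m^2)=V/(\gamma-1)V$.

A *chart* is a sequence of good elements $z_1,\dots,z_m$ such that $z_m$ is a unit and $z_1,\dots,z_{m-1}$ generate $\mathfrak mB$. After a chart is moved to degree $-2$, the elements $\gamma^az_j$ with $0\le a\le p-2$ form a basis of $V$. So every chart gives a presentation as in Theorem A.

Given a chart, we use the following notation:

- $h_j=h(z_j)$ and $N_j=\bar N(z_j)$.
- $\Omega\subset\mathcal E_2(E)$ is the subring generated by the $h_j$ and all $\bar N(y)$. It consists of permanent cycles.
- $\Omega_i=\Omega/(h_1,N_1,\dots,h_i,N_i)$.
- $J_i\subset E_*$ is the ideal generated by the conjugates of $z_1,\dots,z_i$.

**Lemma 4.2.** *The norm induces an injective ring map $\bar N\colon B\to\Omega$, and $\Omega=\bar N(B)\otimes\Lambda(h_1,\dots,h_m)$. For $0\le i<m$ we have $\hat H^*(C;E_*/J_i)=\Omega_i[b^{\pm1}]$.*

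*Proof.* We may assume that the chart lies in degree $-2$. Consider the exact sequence
$$0\to\mathrm{Sym}^{d-1}\mathbb Z[C]\xrightarrow{\mathrm{Tr}\,z}\mathrm{Sym}^d\mathbb Z[C]\to\mathrm{Sym}^d\bar\rho\to0,$$
where $z$ is the generator. The group $C$ permutes the monomials freely, except for the powers of $\nu=\prod_a\gamma^az$. It follows that
$$\mathbb Z[\nu]\otimes(\mathbb Z\oplus\bar\rho)\to\mathrm{Sym}(\bar\rho)$$
is an isomorphism on Tate cohomology. It is therefore a stable equivalence of $p$-local lattices, and such equivalences are preserved by tensor products.

Cup product with the generator of $\hat H^{-1}(C;\bar\rho)$ is an isomorphism $\hat H^*(C;A)\cong\hat H^{*-1}(C;A\otimes\bar\rho)$. So for $S=\mathrm{Sym}_{\mathbb W}\big(\bigoplus_{j>i}\mathbb W\bar\rho\,z_j\big)[(\prod_a\gamma^az_m)^{-1}]$ we obtain
$$\hat H^*(C;S)=\mathbb F[N_{i+1},\dots,N_{m-1},N_m^{\pm1},b^{\pm1}]\otimes\Lambda(h_{i+1},\dots,h_m).$$

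Each $S_t$ is finite over the noetherian ring $S_0^C$. The maximal ideal at which we complete is $C$-stable, so it is the only prime of $S_0$ over its contraction to $S_0^C$. Hence $(E_*/J_i)_t=S_t\otimes_{S_0^C}\widehat{S_0^C}$, and Tate cohomology commutes with this flat base change. Since the $h_j$ are nilpotent, the effect is to complete at the $N_j/N_m$ with $j<m$.

Finally, $\bar N$ is a continuous ring map that kills $J$. It sends $z_j$ to $N_j$ and restricts to Frobenius on $\mathbb F$. So it identifies $B$ with the completed ring on the $N_j$. ∎

From now on write $t_i=t_i(\gamma)$. Recall that $t_m$ is a unit.

**Lemma 4.3.** *The elements $t_1,\dots,t_{m-1}$ generate $\mathfrak mB$.*

*Proof.* Over $B/(t_1,\dots,t_{m-1})$, the series $\gamma x$ is an automorphism $\zeta$ of $F$ with $\zeta^p=1$. The endomorphism $\zeta-1$ has leading term a unit times $x^{p^m}$, so it can be cancelled. Thus $1+\zeta+\dots+\zeta^{p-1}=0$. So $p$ is a unit multiple of $(\zeta-1)^{p-1}$ in $\mathrm{End}(F)$. Hence $[p](x)\equiv0$ modulo $x^{p^n}$, which says that $v_1,\dots,v_{n-1}$ vanish in this quotient. ∎

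### Transgression

**Lemma 4.4.** *We have $p=0$ in $\pi_0\mathcal F^0$.*

*Proof.* Let $z$ be as in Proposition 3.1, and put $c_a=\gamma^az/z\in E_0$. Then $\sum_ac_a=0$. Also $N(c_a)=N(\gamma^az)/N(z)=1$ in $\pi_0E^{hC}=\pi_0(\tau_{\ge0}E)^{hC}$. Since $\bar N\colon E_0\to\pi_0\mathcal F^0$ is additive, $0=\sum_a\bar N(c_a)=p$. ∎

The next lemma is a form of Kudo's transgression theorem.

**Lemma 4.5.** *Let $z$ be good of degree $\ell=2kp-2>0$. Let $y\in\pi_{2k}\mathrm{gr}^0$ be such that $\partial y$ is the image of $h(z)$. Then:*

1. *$y^p$ survives to length $p\ell$.*
2. *$\partial(y^{p-1}h(z))$ is the image of a class in $\pi_\ell\mathcal F^{p\ell}$ with leading term $\doteq\bar N(z)$.*

*Proof.* The hypothesis gives a filtered map $K\to\mathcal F$. Here $K$ has a cell $S^{2k-1}$ in filtration $\ell$, and a cell $S^{2k}$ in filtration $0$ that is attached to it by the identity. The $\mathbb E_\infty$-structure gives a map from the extended power, $D_pK\to\mathcal F$, and $(D_pK)^0\simeq0$.

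We have $D_jS^{2k-1}\simeq0$ for $2\le j<p$. So the only nonzero graded pieces of $D_pK$ are
$$\mathrm{gr}^0=D_pS^{2k},\qquad\mathrm{gr}^\ell=S^{2kp-1},\qquad\mathrm{gr}^{p\ell}=D_pS^{2k-1}.$$
The bottom classes of the first two map to $y^p$ and $y^{p-1}h(z)$.

By the Leibniz rule, the boundary of the first bottom class has leading term $p$ times the second. Lemma 4.4 extends our map over $S/p\otimes D_pK$, where that leading term vanishes. This proves (1).

The lowest homotopy group of $D_pS^{2k-1}$ is $\pi_{2kp-2}=\mathbb Z/p$. A generator defines an operation $\mathcal P\colon\pi_{2k-1}\to\pi_{2kp-2}$ on $\mathbb E_\infty$-rings. On $\mathbb F_p$-algebras it is the Dyer–Lashof operation $\beta Q^k$, up to a unit. Since $(D_pK)^0\simeq0$ and $\mathrm{gr}^0$ is $2kp$-connective, this generator is hit from $\mathrm{gr}^\ell$. So $\partial(y^{p-1}h(z))\doteq\mathcal P(h(z))$.

The leading term of $\mathcal P(h(z))$ is natural in the evenly graded ring $E_*$ with its $C$-action. So we may compute it in $\mathrm{Sym}(\bar\rho z)$, where the relevant Tate group is $\mathbb F_p\bar N(z)$. To see that the coefficient is nonzero, map to $\mathbb F_p[z]$ with trivial action. There $h(z)$ becomes $a\epsilon$, where $\epsilon$ generates $H^1(C;\mathbb F_p)$ and $a\doteq z\beta^{k(p-1)-1}$. The Cartan formula gives $\mathcal P(a\epsilon)\doteq a^p\,\mathcal P(\epsilon)$. In the cochains of a space, $\mathcal P$ of a class of degree one is its Bockstein, up to a unit [Ma]. The Bockstein of $\epsilon$ is nonzero, and (2) follows. ∎

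## 5. Proof of Theorem B

Put $\ell_j=2p^j-2$. Call a good element $z_j\in E_{\ell_j}$ *transgressive* if $\partial(b^{p^{j-1}})$ is the image of $h(z_j)$. For such an element put
$$w_j=h_j\,b^{(p-1)p^{j-1}}.$$

**Lemma 5.1.** *Let $z_1,\dots,z_m$ be a chart with $z_1,\dots,z_i$ transgressive. Then the differentials of length at most $(p-1)\ell_i$ are generated by $d(b^{p^{j-1}})=h_j$ and $d(w_j)\doteq N_j$ for $j\le i$. The next page is $\Omega_i[b^{\pm p^i}]$.*

*Proof.* Use induction on $i$, starting from Lemma 4.2. Put $y=b^{p^{i-1}}$, and write $\Omega_{i-1}=\Omega'\otimes\Lambda(h_i)$. On the page $\Omega_{i-1}[y^{\pm1}]$, the first differential is $d(y)=h_i$, of length $\ell_i$. Its homology is $\Omega'[y^{\pm p}]\{1,w_i\}$.

By Lemma 4.5, the next differential has length $(p-1)\ell_i$, with $d(w_i)\doteq N_i$ and $d(y^p)=0$. The claim follows because $N_i$ is a nonzerodivisor in $\Omega'$. ∎

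To produce transgressive elements, we cone off the ones already found.

**Lemma 5.2.** *In the situation of Lemma 5.1, suppose that $i<m$. There is an equivariant $E$-module map $E\to\bar E$ inducing $E_*\to E_*/J_i$. It can be chosen so that the classes $b^e$ with $0\le e<p^i$ are permanent cycles for $\bar E$.*

*Proof.* Let $R=\tau_{\ge0}E$, and let $K_j$ be the cofibre of the map $R\otimes T_{p^{j-1}}\to R$ given by $z_j$. With tensor and symmetric powers taken over $R$, put
$$K=\bigotimes_{j\le i}K_j^{\otimes(p-1)},\qquad\bar E=E\otimes\bigotimes_{j\le i}\mathrm{Sym}^{p-1}K_j .$$
Since $(p-1)!$ is invertible, the symmetric powers are summands of tensor powers. The cells of $\mathrm{Sym}^{p-1}K_j$ are given by the exterior powers of $\bar\rho$. Its cellular chain complex is the Koszul complex on $z_j,\gamma z_j,\dots,\gamma^{p-2}z_j$. Taken over all $j\le i$, these elements form a regular sequence in $E_*$. So $\pi_*\bar E=E_*/J_i$.

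Each $K_j$ is connective with $\pi_0K_j=E_0$. The obstruction to lifting $b^{p^{j-1}}$ to $K_j^{tC}$ is the image of $h(z_j)$, and this image is zero by construction. Multiplying such lifts according to the base $p$ expansion of $e$ lifts $b^e$ to $K^{tC}$. Now map along $K\to\tau_{\ge0}\bar E$. ∎

**Proposition 5.3.** *There are transgressive elements $z_1,\dots,z_m$ with $z_i\doteq t_i$ in $B/(t_1,\dots,t_{i-1})$.*

*Proof.* Suppose that $z_1,\dots,z_{i-1}$ have been found. By Lemma 4.3 and (2), they extend to a chart. Form $\bar E$ from $z_1,\dots,z_{i-1}$.

Put $y=b^{p^{i-1}}$. Let $\ell$ be the largest integer at most $\ell_i$ such that $y$ survives to length $\ell$ for $E$. If $i>1$, then $\ell\ge p\ell_{i-1}$ by Lemma 4.5. So by Lemma 5.1,
$$\eta:=d_{\ell+1}(y)\in\Omega_{i-1}[y^{\pm1}],\qquad\text{and }\eta\ne0\text{ if }\ell<\ell_i .$$

The page $\mathcal E_2(\bar E)=\Omega_{i-1}[b^{\pm1}]$ is free over $\Omega_{i-1}[y^{\pm1}]$ on the permanent cycles $b^e$ with $0\le e<p^{i-1}$. By the Leibniz rule, the spectral sequence of $\bar E$ has no differentials of length less than $\ell$, and
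$$d_{\ell+1}(y^ab^e)=a\,\eta\,y^{a-1}b^e.\tag{3}$$

Let $X=\mathbb{CP}^{p^i}$, and let $c\in H^2(X;\mathbb Z)$ be the generator. We compute the differential on $c$ for the two filtrations
$$\mathrm{map}(X,\tau_{\ge*}\bar E)^{hC}\longrightarrow\mathrm{map}(X,\tau_{\ge*}\bar E)^{tC}.$$

*The Tate side.* Regard $x$ as a class in $(\tau_{\ge0}E)^2(X)$, and take its norm. In ordinary cohomology, the norm of $c$ is the Euler class $\prod_{a}(c+a\beta)=c^p-\beta^{p-1}c$. The identification in (T2) divides this by $-\beta^{p-1}$. Hence
$$f=c-b^{p-1}c^p$$
is a permanent cycle.

The powers $f,\dots,f^{p^i}$ split this spectral sequence as a sum of copies of that of $\bar E$. In particular it has no differentials of length less than $\ell$. By telescoping,
$$c=\sum_{j=0}^ib^{p^j-1}f^{p^j}.$$
The terms with $j<i$ are permanent cycles. Since $b^{p^i-1}=y^{p-1}b^{p^{i-1}-1}$ and $f^{p^i}=c^{p^i}$, formula (3) gives
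$$d_{\ell+1}(c)=-\eta\,b^{(p-1)p^{i-1}-1}\,c^{p^i}.\tag{4}$$

*The fixed point side.* The initial page is $H^*(C;\bar E_*)\otimes\tilde H^*(X)$. In odd stems it injects into the initial Tate page. So $c$ also survives to length $\ell$ here, and its differential is represented by a class mapping to (4).

The coefficient of $c^{p^i}$ in that class lies in $H^s(C;\bar E_\ell)$, where $s=\ell+3-2p^i$. If $\ell<\ell_i$, then $s<0$, because $\ell$ is even. That would force $\eta=0$, a contradiction. Therefore $\ell=\ell_i$, and the differential is represented by
$$\alpha\,c^{p^i},\qquad\alpha=-\eta\,b^{(p-1)p^{i-1}-1}\in H^1(C;\bar E_{\ell_i}).$$

*Identification of $\alpha$.* Choose an equivariant lift of $c$ to $\tau_{[0,\ell_i)}\bar E$. Lift it further, nonequivariantly, to
$$x'=x+a_2x^2+\dots+a_{p^i}x^{p^i}\in\bar E^2(X).$$
The obstruction in $H^1(C;-)$ to making this last lift equivariant is the cocycle $\gamma\mapsto\gamma x'-x'$. So this cocycle represents $\pm\alpha\,x^{p^i}$.

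Now reduce coefficients to $\bar E_*/J=B/(t_1,\dots,t_{i-1})$. There $\gamma$ acts trivially on coefficients, and $\gamma x=x-t_ix^{p^i}$ on $X$. Hence $\gamma x'-x'=-t_ix^{p^i}$, and $\alpha(\gamma)=\pm t_i$ in this quotient.

We have shown that $\partial y$ lifts to $\pi_{2p^{i-1}-1}\mathcal F^{\ell_i}$. By Lemma 4.1, a lift has the form $h(z_i)$, so $z_i$ is transgressive. The leading term of $h(z_i)$ represents $\eta$. By Lemma 4.1 again, $z_i\doteq\alpha(\gamma)\doteq t_i$ in $B/(t_1,\dots,t_{i-1})$. ∎

By Lemma 4.3, these elements $z_1,\dots,z_m$ form a chart, and we fix it from now on. Lemmas 4.2 and 5.1 then give the initial page and the differentials in Theorem B.

The last differential has image $\mathbb F[\delta^{\pm1},b^{\pm p^m}]$, and the next page is zero. In particular $b^{\pm p^m}$ are boundaries, and hence permanent cycles. The following corollary completes the proof of Theorem B.

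**Corollary 5.4.** *The $C$-spectra $S^{j(\lambda-2)}\otimes E$ and $E$ are equivalent if and only if $p^m\mid j$. In that case they are equivalent as $E$-modules. Moreover,*
$$S^{\lambda-2}\otimes E\simeq\Sigma^{2(p+\dots+p^m)}E,$$
*and the minimal period of $E$ is $2p^{m+1}$.*

*Proof.* By (T2), $\mathcal F^*(S^{j(\lambda-2)}\otimes E)\simeq\Sigma^{-2j}\mathcal F$. An equivalence with $\mathcal F$ must preserve the bidegrees hit by the last differential. This forces $p^m\mid j$.

Conversely, if $p^m\mid j$, then $b^j$ is a permanent cycle. By (T3), it lifts to $\pi_0(S^{j(\lambda-2)}\otimes\tau_{\ge0}E)^{hC}$. The underlying class is a generator modulo traces. Traces lie in $\mathfrak m$, so it is a generator, and it defines the equivalence.

The unit $N(u)$ gives $\Sigma^{2p}E\simeq S^{-(p-1)(\lambda-2)}\otimes E$. Raising this to the power $(p^m-1)/(p-1)$ gives the displayed formula. It also shows that $\Sigma^{2p}$ has order exactly $p^m$ on $E$. Every period is even, so the minimal period is $2p^{m+1}$. ∎

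## 6. Proof of Theorem C

We use the algebraic form of Gross–Hopkins duality [HG, St]:
$$\pi_*IE\cong\Sigma^{-n}E_*\langle\det\rangle$$
as twisted $\mathbb G_n$-modules. The determinant is trivial on $C$. So $A=\pi_nM_nE$ is the Pontryagin dual of $E_0$, compatibly with the actions of $E_0$ and $C$.

By Tate duality, $\hat H^{-1}(C;A)$ is dual to the local ring $\hat H^0(C;E_0)$, whose residue field is $\mathbb F$. Consequently the socle of $A$ maps isomorphically onto the socle of $\hat H^{-1}(C;A)$.

We will find a socle class that is not a boundary in the Tate spectral sequence of $M_nE$, and then dualize it.

**Step 1: reduction to local cohomology of $\mathcal F$.** For $0\le j<n$, put
$$a_j=N(v_ju^{1-p^j})\in\pi_0(\tau_{\ge0}E)^{hC},\qquad v_0=p.$$
Modulo $(v_0,\dots,v_{j-1})$, the underlying class of $a_j$ is a unit times $v_j^p$. So these classes generate an ideal with radical $\mathfrak m$.

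Let $\Gamma_a$ be the associated stable Koszul complex, as in [GM, §3.3]. Then $\Gamma_aE\simeq M_nE$ as $C$-spectra. Local cohomology of $E_*$ is concentrated in degree $n$, so
$$\Gamma_a\tau_{\ge t}E\simeq\tau_{\ge t-n}M_nE.\tag{5}$$

For $j<m$, let $Q_j\in\pi_{\ell_j}\mathcal F^{p\ell_j}$ be the lift of $\partial w_j$ given by Lemma 4.5. Its leading term is $\doteq N_j$. Let $\Gamma_Q$ be the stable Koszul complex on $Q_1,\dots,Q_{m-1}$ in filtered $\mathcal F$-modules. Consider the module maps
$$(\Gamma_a\tau_{\ge*}E)^{tC}\longleftarrow\Gamma_a\mathcal F\longleftarrow\Gamma_a\Gamma_Q\mathcal F\longrightarrow\Gamma_Q\mathcal F .$$

All three are equivalences on graded pieces. For the first, this holds because Tate cohomology commutes with filtered colimits. For the other two, it holds because $(a_0,\dots,a_{n-1})$ and $(N_1,\dots,N_{m-1})$ have the same radical in $\Omega[b^{\pm1}]$.

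So, with the reindexing (5), the Tate spectral sequence of $M_nE$ is the spectral sequence of $\Gamma_Q\mathcal F$. Its initial page is
$$\Sigma^{1-m}\,\Omega/(N_1^\infty,\dots,N_{m-1}^\infty)\,[b^{\pm1}],$$
where the suspension shifts stems.

**Step 2: the differentials.** For $0\le j<m$, $e\ge1$ and $\omega\in\Omega$, the class
$$\frac{\omega\,w_1\cdots w_j}{N_1\cdots N_j\,(N_{j+1}\cdots N_{m-1})^e}\tag{6}$$
is a permanent cycle. Indeed, $w_k$ is a permanent cycle in the cofibre $\mathcal F/Q_k$, by the definition of $Q_k$. So $\omega w_1\cdots w_j$ is a permanent cycle in
$$\mathcal F/(Q_1,\dots,Q_j,Q_{j+1}^e,\dots,Q_{m-1}^e).$$
A shift of this module maps to $\Gamma_Q\mathcal F$, carrying that class to (6) up to a unit.

We claim that the page after length $(p-1)\ell_j$ is spanned over $\mathbb F[b^{\pm p^j}]$ by the classes (6), and that it is a shifted copy of
$$\Omega_j/(N_{j+1}^\infty,\dots,N_{m-1}^\infty)\,[b^{\pm p^j}].$$

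This holds for $j=0$. Assume it for $j$. Since the classes (6) are permanent cycles, Theorem B and the Leibniz rule determine the next two differentials. The first is $d(b^{p^j})=h_{j+1}$, acting on a module that is free over $\Lambda(h_{j+1})$. It leaves two summands, indexed by $1$ and $w_{j+1}$. The second differential maps the latter summand to the former by multiplication by $N_{j+1}$, up to a unit.

If $j+1<m$, this multiplication is onto, and its kernel is spanned by the classes (6) for $j+1$. This proves the claim. If $j+1=m$, the multiplication is an isomorphism. Thus the class
$$\frac{w_1\cdots w_m}{N_1\cdots N_{m-1}}=\frac{h_1\cdots h_m}{N_1\cdots N_{m-1}}\,b^{p^m-1}$$
supports a nonzero differential. In particular it is not a boundary.

Multiply this class by the invertible permanent cycles $b^{-p^m}$ and $\delta^k$, choosing $k$ so that the result $\sigma$ lies in stem $-1$. Then $\sigma$ is not a boundary.

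To find its filtration, note that the quantity $t-p\cdot(\text{stem})$ equals $0$ on norms, $p-2$ on each $h_j$, and $2p$ on $b^{-1}$. The suspension $\Sigma^{1-m}$ adds $p(m-1)$. So for $\sigma$,
$$t+p=m(p-2)+2p+p(m-1),\qquad\text{that is, }t=2n.$$
By (5), $\sigma\in\pi_{-1}(\Sigma^nHA)^{tC}$. It is killed by $h_1,\dots,h_m$ and $N_1,\dots,N_{m-1}$, so it lies in the socle.

**Step 3: dualizing.** Put $Y=S^{2-\lambda-\frac n2\lambda}\otimes M_nE$, so that $\pi_0Y=A$. By (T2), $\sigma$ becomes a nonzero socle class in $\pi_1(HA)^{tC}=\hat H^{-1}(C;A)$, and it is not a boundary for $Y$. Represent it by an element $s$ of the socle of $A$.

We claim that $s$ has nonzero image in $\pi_0Y_{hC}$. Suppose not. Then for some $r$, the class of $s$ in $\pi_0(HA)_{hC}$ is the boundary of a class in $\pi_1(\tau_{[-r,-1]}Y)_{hC}$. This group equals $\pi_2(\tau_{[-r,-1]}Y)^{tC}$, because the homotopy fixed points of $\tau_{[-r,-1]}Y$ lie in negative degrees. Since $\hat H^{-1}(C;A)$ injects into $\pi_0(HA)_{hC}$, it follows that $\sigma$ is a boundary. This is a contradiction.

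Choose a homomorphism $\pi_0Y_{hC}\to\mathbb Q/\mathbb Z$ that is nonzero on $s$. It is an element of
$$\pi_0\,\mathrm{map}(Y,I_{\mathbb Q/\mathbb Z})^{hC}=\pi_0\big(S^{\lambda+\frac n2\lambda-2}\otimes IE\big)^{hC}.$$
Its underlying functional is nonzero on the socle of $A$, so it generates the dual module $E_0$. This proves
$$IE\simeq S^{2-\lambda-\frac n2\lambda}\otimes E .$$
By Corollary 5.4, the right side is the suspension of $E$ by
$$-n-\Big(\frac n2+1\Big)\,2p\,\frac{p^m-1}{p-1}\equiv d_1\pmod{2p^{m+1}}.$$

**Step 4: larger groups.** Let $G$ and $d$ be as in Theorem C, and put $G_0=G\cap\mathbb S_n$. Take $C$ to be the Sylow $p$-subgroup of $G_0$, which is normal in $G$.

The class $1/(pv_1\cdots v_{n-1})$ is an invariant socle element of $\pi_*M_nE$. It has degree $-d_0$, where $d_0=2\frac{p^n-1}{p-1}-n$. Also, $u^q$ is $G_0$-invariant modulo $\mathfrak m$. So $G_0$ acts trivially on the line $\pi_dIE/\mathfrak m$.

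By Step 3, there is a class $g\in\pi_d(IE)^{hC}$ whose underlying class is a generator. For $a\in\mathbb W$, the transfer of $N(a)g$ from $C$ to $G$ reduces modulo $\mathfrak m$ to
$$q\sum_{\tau\in G/G_0}\tau(a^p)\,\tau(g).$$
The group $G/G_0$ acts faithfully on $\mathbb F$. So this sum is nonzero for some $a$, by the linear independence of field automorphisms. Thus $IE\simeq\Sigma^dE$ as $G$-equivariant $E$-modules.

Finally, $I(E^{hG})\simeq(IE)^{hG}$, by the $K(n)$-local vanishing of Tate spectra (see [HLS, §2.2]). ∎

For $m=1$ we get $d_1\equiv(p-1)^2$ modulo $2p^2$, which is the shift found in [BBS]. For $p=3$, $n=2$ and $q=4$ we get the familiar value $d\equiv22$ modulo $72$.

## 7. Proof of Theorem D

Tensor products in this section are $K(n)$-local. We use two known facts.

* By [BGHS], the $K(n)$-local Spanier–Whitehead dual of $E$ satisfies $DE\simeq S^{-\mathfrak g}\otimes E$ as a $C$-spectrum. Here $\mathfrak g$ is the real representation of $C$ with the character of its conjugation action on the division algebra $D$.
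* By [BBGS], $E\otimes S\langle\det\rangle\simeq E$ equivariantly for the kernel of $\det$, and in particular for $C$.

The element $\gamma$ has each primitive $p$th root of unity as an eigenvalue with multiplicity $m$. So $\mathfrak g$ has the character of $m^2\,\bar\rho\otimes\bar\rho$. That is,
$$\mathfrak g=m^2\big((p-2)\rho+1\big),\qquad S^{\mathfrak g}\simeq S^{\,n^2+\frac n2m(p-2)(\lambda-2)}.$$
Since $IE\simeq DE\otimes IS^0$, Theorem C gives an equivalence of $C$-spectra
$$E\otimes P_n\simeq S^{\mathfrak g-n^2+n}\otimes IE\simeq S^{c(\lambda-2)}\otimes E .$$
Iterating gives $E\otimes P_n^{\otimes j}\simeq S^{jc(\lambda-2)}\otimes E$. By Corollary 5.4, if $P_n^{\otimes j}$ is trivial, then $p^m\mid jc$.

It remains to check that $p^m\nmid c$. We have $2c\equiv2m^2+m-2$ modulo $p$. This is nonzero if $m\le2$ or if $p=3$. If $m\ge3$ and $p\ge5$, then $0<c<m^2p^2/2\le p^m$. So $P_n$ is nontrivial in every case. ∎

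## References

[BBGS] T. Barthel, A. Beaudry, P. Goerss, V. Stojanoska, *Constructing the determinant sphere using a Tate twist*, Math. Z. 301 (2022).

[BBS] T. Barthel, A. Beaudry, V. Stojanoska, *Gross–Hopkins duals of higher real K-theory spectra*, Trans. Amer. Math. Soc. 372 (2019).

[BGHS] A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, *Dualizing spheres for compact p-adic analytic groups and duality in chromatic homotopy*, Invent. Math. 229 (2022).

[BHSZ] A. Beaudry, M. Hill, X. D. Shi, M. Zeng, *Models of Lubin–Tate spectra via Real bordism theory*, Adv. Math. 392 (2021).

[BR] E. Belmont, R. Ray, *Towards the p = 3 Kervaire invariant problem*, arXiv:2507.10157.

[GM] J. P. C. Greenlees, L. Meier, *Gorenstein duality for Real spectra*, Algebr. Geom. Topol. 17 (2017); arXiv:1607.02332.

[HG] M. Hopkins, B. Gross, *The rigid analytic period mapping, Lubin–Tate space, and stable homotopy theory*, Bull. Amer. Math. Soc. 30 (1994).

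[HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[HLS] D. Heard, G. Li, X. D. Shi, *Picard groups and duality for Real Morava E-theories*, Algebr. Geom. Topol. 21 (2021).

[HS] J. Hahn, X. D. Shi, *Real orientations of Lubin–Tate spectra*, Invent. Math. 221 (2020).

[HSW] J. Hahn, A. Senger, D. Wilson, *Odd primary analogs of Real orientations*, Geom. Topol. 27 (2023).

[Ma] J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168 (1970).

[Na] L. Nave, *The Smith–Toda complex V((p+1)/2) does not exist*, Ann. of Math. 171 (2010).

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[OAI] OpenAI, *The Kervaire invariant problem at the prime three*, preprint, September 2026, github.com/openai/math.

[Ra] D. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, 2nd ed., AMS Chelsea, 2004.

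[St] N. Strickland, *Gross–Hopkins duality*, Topology 39 (2000).
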